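\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\diag}{diag}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\mpr}{\mathfrak{p}}
\newcommand{\mq}{\mathfrak{q}}
\newcommand{\mr}{\mathfrak{r}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rankin--Selberg twists and the Burgess barrier]{Twisted Rankin--Selberg $L$-functions over number fields and the Burgess barrier}
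\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1,\pi_2$ be fixed unitary cuspidal representations of $\GL_2$ over a number field, and let $\chi$ be a Hecke character whose conductor is a prime ideal of norm $q$. We prove
\[L(1/2,\pi_1\times\pi_2\otimes\chi)\ll q^{3/4}\exp\bigl(-\tfrac14\sqrt{\log q/\log\log q}\bigr),\]
which lies below the Burgess threshold $q^{3/4}$, and an analogous bound for triple products. The exponent $3/4$ comes from an inequality on $\PGL_2(\mathbb{F}_q)$, which we show to be sharp when $q$ is a square. The further saving comes from a resonator built out of auxiliary levels.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Blomer and Harcos \cite{BH} used the spectral expansion of a product of two cusp forms to bound character twists of $\GL_2$ $L$-functions over totally real fields. Under the Ramanujan--Petersson conjecture their bound is $C^{3/16+\eps}$, where $C$ is the conductor. This is the exponent that Burgess \cite{Bu} found for Dirichlet $L$-functions, and they observe in \cite[Section~3.1]{BH} that unrelated methods all stop there. For $\GL_2$ twists the dependence on the Ramanujan--Petersson conjecture can be removed, see \cite{By,BH1} over $\mathbb{Q}$ and \cite{Ya} over number fields. The cubic moments of Conrey--Iwaniec \cite{CI} and Petrow--Young \cite{PY} go further, but they need a family of nonnegative central values of degree two.

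In this paper we pass below $C^{3/16}$ for two families of degree four and eight. The ramification is at a single prime, so no factorization of the modulus is available. Let $K$ be a number field, let $\pi_1,\pi_2$ be unitary cuspidal representations of $\GL_2(\A_K)$, and let $\mq$ be a prime ideal of sufficiently large norm $q$. Put
\[\EE(q):=\exp\sqrt{\frac{\log q}{\log\log q}}.\]

\begin{theorem}\label{thm1}
Every unitary Hecke character $\chi$ of conductor $\mq$ satisfies
\[L(1/2,\pi_1\times\pi_2\otimes\chi)\ll q^{3/4}\,\EE(q)^{-1/4}.\]
The implied constant depends only on $K$, $\pi_1$, $\pi_2$ and a compact set containing $\chi_\infty$.
\end{theorem}

\begin{remark}
Here $C\asymp q^4$, so the convexity bound is $q^{1+\eps}$ and the Burgess threshold is $q^{3/4}$. Subconvexity for this family is known from Harcos--Michel \cite{HM} and Michel--Venkatesh \cite{MV}, with later work by Hu--Michel--Nelson \cite{HMN} and Ghosh \cite{Gh}. The exponents in these papers are considerably larger than $3/4$. Theorem~\ref{thm1} is unconditional, and it covers any bounded part of the critical line because $\chi$ may be multiplied by $|\cdot|^{it}$.
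\end{remark}

\begin{remark}
The natural goal is a power saving over $q^{3/4}$, and ultimately the Weyl bound $q^{2/3+\eps}$. We reach neither. The factor $\EE(q)$ exceeds every power of $\log q$ but no power of $q$.
\end{remark}

Our second result concerns triple products. We call an irreducible representation $\rho$ of $\PGL_2(\mo/\mq)$ \emph{ramified} if it is neither one-dimensional nor the Steinberg representation. Let $\mathcal{F}(\rho,T)$ be the set of cuspidal representations $\pi$ of $\PGL_2(\A_K)$ that are spherical at every place other than $\mq$, have Laplace eigenvalues at most $T$, and contain $\rho$ on restriction to $\GL_2(\mo_\mq)$. A local representation of $\PGL_2(K_\mq)$ of conductor $\mq^2$ always contains some ramified $\rho$.

\begin{theorem}\label{thm2}
Assume that $K$ is totally real, and that $\pi_1,\pi_2$ are spherical at all places and have trivial central character. Then for every ramified $\rho$,
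\[\sum_{\pi\in\mathcal{F}(\rho,T)}\frac{L(1/2,\pi_1\times\pi_2\times\pi)}{L(1,\pi,\Ad)}\ll_{K,\pi_1,\pi_2,T}q^{3/2}\,\EE(q)^{-1/2}.\]
\end{theorem}

\begin{remark}
The terms are nonnegative and have conductor $C\asymp q^8$. Thus the whole sum lies below the Burgess threshold $q^{3/2}$ for a single term.
\end{remark}

Both theorems follow from a bound for the $L^2$-norm of a product of two cusp forms, stated as Theorem~\ref{thm3} in Section~\ref{products}. Its proof has two steps.

The first step regroups a fourfold product $\phi_1\phi_2\cdot\overline{\phi_1\phi_2}$ as $\phi_1\overline{\phi_1}\cdot\phi_2\overline{\phi_2}$. This device goes back to Bernstein--Reznikov \cite{BR} and Reznikov \cite{Re}, and it is central in \cite{MV,BJN}. It is the period form of the spectral reciprocity studied in \cite{BK}. As in \cite{CI,PY}, the weights on the dual side are character sums that we bound by Deligne's theorem. This step alone yields the exponents $3/4$ and $3/2$. It holds for arbitrary vectors in a representation of a finite group, and Lemma~\ref{sharp} shows that in this generality it is sharp up to a constant.

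The second step is global, and it is the main point of the paper. We raise the level by an auxiliary ideal and average over that ideal, in the spirit of Iwaniec \cite{Iw}. Each representation then reappears through two oldforms at every auxiliary prime. If the bound from the first step were attained, the oldforms would give the dual family twice the bias in its Hecke eigenvalues that it actually has. We turn this discrepancy into a saving by the resonance method of Soundararajan \cite{So}, which was designed to produce large values and here gives an upper bound.

Section~\ref{partI} contains the computations over the residue field and the passage from periods to $L$-values. Section~\ref{partII} contains the resonance argument.

\section{Part I: Background on finite and automorphic representations}\label{partI}

\subsection{Basic notation}

\subsubsection{The residue field}
Let $k:=\mo/\mq$, where $q=\#k$ is large and odd, and fix a nontrivial additive character $e$ of $k$. For an \'etale $k$-algebra $B$ and a character $\nu$ of $B^\times$ we write $\tau(\nu):=\sum_{b\in B^\times}\nu(b)e(\tr b)$. Characters of $k^\times$ are extended by zero to $k$. The space $\CC[\Sigma]$ of functions on a finite set $\Sigma$ carries the inner product given by counting measure. Inner products are linear in the first variable.

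Let $\mathsf{G}:=\PGL_2(k)$, with diagonal subgroup $\mathsf{A}$ and upper unipotent subgroup $\mathsf{N}$. Each irreducible representation $\sigma$ of $\mathsf{G}$ is self-dual and has a parameter $(B_\sigma,\nu_\sigma)$. If $\sigma$ is a constituent of the representation induced from $(\mu,\mu^{-1})$, then $B_\sigma=k\times k$ and $\nu_\sigma=(\mu,\mu^{-1})$. If $\sigma$ is cuspidal, then $B_\sigma$ is the quadratic extension of $k$ and $\nu_\sigma$ is a character to which $\sigma$ is attached.

Put
\[\PP:=\PP^1(k),\qquad Y:=\{(x_1,x_2)\in\PP\times\PP\mid x_1\neq x_2\}\cong\mathsf{G}/\mathsf{A}.\]
Let $\rho$ be ramified. Then $\nu_\rho\neq1$ and $q-1\le\dim\rho\le q+1$. The restriction of $\rho$ to $\mathsf{A}$ is the sum of the regular representation and $\rho^{\mathsf{N}}$, and
\begin{equation}\label{jacquet}
\rho^{\mathsf{N}}\text{ contains no nonzero $\mathsf{A}$-fixed vector.}
\end{equation}
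Hence $\rho$ occurs exactly once in $\CC[Y]$ and does not occur in $\CC[\PP]$. We write $V_\rho\subseteq\CC[Y]$ for the unique copy of $\rho$ in $\CC[\PP\times\PP]$, and $P_\rho$ for the orthogonal projection onto it.

\subsubsection{Adele groups}
Let $\A:=\A_K$, let $Z$ be the centre of $\GL_2$, and let $\KK=\prod_v\KK_v$ be the standard maximal compact subgroup of $\GL_2(\A)$. Compact groups and the quotient
\[X:=\GL_2(K)Z(\A)\backslash\GL_2(\A)\]
carry invariant probability measures. Right translation is written $h\phi(g):=\phi(gh)$. We put $a(y):=\diag(y,1)$. For a prime ideal $\mpr$ with uniformizer $\varpi_\mpr$ we put $p:=\N\mpr$ and $a_\mpr:=a(\varpi_\mpr)\in\GL_2(K_\mpr)$. For a squarefree ideal $\mr$ we put $a_\mr:=\prod_{\mpr\mid\mr}a_\mpr$.

We write $\theta:=7/64$, which is an admissible exponent towards the Ramanujan--Petersson conjecture at every place of $K$ by \cite{BB}. Let $S$ consist of the archimedean places, the primes dividing $2$ or the different, and the primes at which $\pi_1$ or $\pi_2$ ramifies. We assume $\mq\notin S$. Let $\omega$ be the product of the central characters of $\pi_1$ and $\pi_2$.

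Throughout, $\phi_i\in\pi_i$ is a smooth pure tensor of norm $1$ that is spherical outside $S$ and independent of $\mq$. It is bounded and rapidly decreasing. Implied constants may depend on $K$ and the $\phi_i$, but never on $\mq$ or $\rho$.

\subsection{Cross-ratio operators}

For $x,x'\in\PP$ let $[x,x']$ be the determinant of a pair of representing vectors. For $\bx=(x_1,x_2)$ and $\bx'=(x_3,x_4)$ in $Y$ the cross-ratio
\[w(\bx,\bx'):=\frac{[x_1,x_3][x_2,x_4]}{[x_1,x_2][x_3,x_4]}\in k\]
is well defined, symmetric and $\mathsf{G}$-invariant. For a nontrivial character $\alpha$ of $k^\times$ let $C_\alpha$ be the operator on $\CC[Y]$ with matrix $\alpha(w(\bx,\bx'))$. Let $J$ denote the involution $(x_1,x_2)\mapsto(x_2,x_1)$ of $Y$, and also the unitary operator that it induces.

\begin{lemma}\label{eigen}
The operator $C_\alpha J$ acts on the $\sigma$-isotypic part of $\CC[Y]$ by the scalar
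\[c_\sigma(\alpha)=\pm\,q\,\frac{\tau(\nu_\sigma\cdot\bar\alpha\circ\Nm)}{\tau(\bar\alpha)^2},\]
where the sign depends only on $B_\sigma$.
\end{lemma}

\begin{proof}
Let $\bx_0:=(\infty,0)$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(k)$ we have $w(\bx_0,Jg\bx_0)=ad/\det g$. Hence for $f\in\CC[Y]$ and $\gamma\in\GL_2(k)$,
\[C_\alpha Jf(\gamma\bx_0)=\frac1{(q-1)^2}\sum_{g\in\GL_2(k)}\alpha(ad)\,\bar\alpha(\det g)\,f(\gamma g\bx_0).\]
We insert $\alpha(ad)=\tau(\bar\alpha)^{-2}\sum_\delta\bar\alpha(\det\delta)\,e(\tr g\delta)$, where $\delta$ runs over the $(q-1)^2$ invertible diagonal matrices. These fix $\bx_0$, so the substitution $g\mapsto\gamma^{-1}g\gamma\delta^{-1}$ gives
\[C_\alpha Jf(\bx)=\tau(\bar\alpha)^{-2}\sum_{g\in\GL_2(k)}e(\tr g)\,\bar\alpha(\det g)\,f(g\bx).\]
The sum is the action of a central element of the group algebra. Since $\sigma$ is self-dual, its eigenvalue on the $\sigma$-isotypic part is the matrix Gauss sum of $\sigma\otimes\bar\alpha$. By Kondo's formula \cite{Ko} this equals $q\,\tau(\nu_\sigma\cdot\bar\alpha\circ\Nm)$ if $B_\sigma$ is split, and the negative of that expression otherwise.
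\end{proof}

\subsection{Gauss sums and Kloosterman sums}

\begin{lemma}\label{deligne}
If $\rho$ is ramified and $\sigma$ is any irreducible representation of $\mathsf{G}$, then
\[\sum_{\alpha\neq1}c_\rho(\alpha)c_\sigma(\alpha)\ll q^{5/2}.\]
\end{lemma}

\begin{proof}
Let $B:=B_\rho\times B_\sigma$ and $\nu:=(\nu_\rho,\nu_\sigma)$. Since $|\tau(\bar\alpha)|^2=q$, the sum equals
\[\pm q^{-2}\sum_{\alpha\ne1}\tau(\nu\cdot\bar\alpha\circ\Nm)\,\overline{\tau(\bar\alpha)^4}.\]
Including $\alpha=1$ changes this by at most $1$. For $t\in k^\times$ put
\[\Kl_\nu(t):=\sum_{\substack{b\in B^\times\\ \Nm b=t}}\nu(b)e(\tr b),\qquad \Kl(t):=\sum_{b_1b_2b_3b_4=t}e(b_1+b_2+b_3+b_4).\]
By orthogonality of characters, the completed expression is
\begin{equation}\label{klsum}
\pm q^{-2}(q-1)\sum_{t\in k^\times}\Kl_\nu(t)\overline{\Kl(t)}.
\end{equation}

We use the following facts from \cite[Theorems~4.1.1 and~7.4.1, and Section~8.8]{Ka}. Up to sign, $\Kl_\nu$ is the trace function of a lisse sheaf on $\mathbb{G}_m$ of rank $4$ that is pure of weight $3$. Over an extension of $k$ splitting $B$, it is geometrically isomorphic to the Kloosterman sheaf whose four multiplicative characters are the components of $\nu$. It is therefore geometrically irreducible, all its slopes at $\infty$ equal $1/4$, and it is tame at $0$ with local monodromy given by those four characters. The same holds for $\Kl$, with four trivial characters.

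Since $\nu_\rho\ne1$, only the second sheaf is unipotent at $0$, so the two are not geometrically isomorphic. The tensor product of the first with the dual of the second thus has $H^0_c=H^2_c=0$. It has rank $16$, it is tame at $0$, and its slopes at $\infty$ are at most $1/4$, so $\dim H^1_c\le4$. By Deligne's theorem \cite{De} the sum over $t$ in \eqref{klsum} is at most $4q^{7/2}$ in absolute value.
\end{proof}

\subsection{A crossing formula}

\begin{lemma}\label{crossing}
For each ramified $\rho$ there is a bilinear form $\mathcal{B}$ on $\CC[\PP\times\PP]$ with
\[\mathcal{B}(U,V)\ll q^{-1/2}\|U\|\|V\|,\]
such that for all $u,v\in\CC[\PP]$,
\[\|P_\rho(u\otimes v)\|^2=\mathcal{B}(\bar u\otimes u,\bar v\otimes v)+O\bigl(q^{-1}\|u\|^2\|v\|^2\bigr).\]
The implied constants are absolute.
\end{lemma}

\begin{proof}
We first determine the matrix $P_\rho(\bx,\bx')$, which is $\mathsf{G}$-invariant and supported on $Y\times Y$. Its diagonal entries equal $\beta:=\dim\rho/\#Y\asymp q^{-1}$. By multiplicity one, $J$ acts on $V_\rho$ by a sign $\epsilon$.

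Fix $\bx=(x_1,x_2)$. Its stabilizer has the following orbits on $\bx'=(x_3,x_4)\in Y$:
\begin{itemize}
\item the point $\bx$, and two orbits of size $q-1$ on which exactly one of $x_3=x_1$, $x_4=x_2$ holds; together these form the set $w=0$;
\item the point $J\bx$, and two orbits of size $q-1$ on which exactly one of $x_3=x_2$, $x_4=x_1$ holds; together these form the set $w=1$;
\item for each $t\in k\setminus\{0,1\}$ the set $w=t$, of size $q-1$.
\end{itemize}
As $\rho$ does not occur in $\CC[\PP]$, the sum of $P_\rho(\bx,\bx')$ over $x_3$ alone, or over $x_4$ alone, vanishes. So $P_\rho(\bx,\cdot)$ equals $-\beta/(q-1)$ on the two large orbits with $w=0$. It equals $\epsilon\beta$ at $J\bx$, and $-\epsilon\beta/(q-1)$ on the two large orbits with $w=1$.

Let $D(t)$ be the sum of $P_\rho(\bx,\bx')$ over the set $w=t$. Then $D(0)=-\beta$, $D(1)=-\epsilon\beta$, and $\sum_{t\neq0}D(t)=\beta$. For $\alpha\neq1$, Lemma~\ref{eigen} gives
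\[\sum_t\alpha(t)D(t)=(P_\rho C_\alpha)(\bx,\bx)=\epsilon\beta c_\rho(\alpha).\]
Define
\[\widetilde P:=\frac{\epsilon\beta}{(q-1)^2}\sum_{\alpha\ne1}c_\rho(\alpha)C_{\bar\alpha}.\]
The entries of $\widetilde P$ vanish where $w=0$. Elsewhere they equal $D(w)/(q-1)-\beta/(q-1)^2$, by Fourier inversion on $k^\times$. Consequently $(P_\rho-\widetilde P)(\bx,\bx')$ is $O(\beta)$ for $\bx'\in\{\bx,J\bx\}$, is $O(\beta/q)$ at the $O(q)$ other points with $w\in\{0,1\}$, and is $O(\beta/q^2)$ at all remaining points. The Schur test shows that $P_\rho-\widetilde P$ has operator norm $O(1/q)$.

It remains to consider
\[\langle\widetilde P(u\otimes v),u\otimes v\rangle=\frac{\epsilon\beta}{(q-1)^2}\sum_{\alpha\neq1}c_\rho(\alpha)\sum\bar\alpha\left(\frac{[x_1,x_3][x_2,x_4]}{[x_1,x_2][x_3,x_4]}\right)\bar u(x_1)\bar v(x_2)u(x_3)v(x_4),\]
where the inner sum is over the quadruples for which all four brackets are nonzero. Interchanging $x_2$ and $x_3$ inverts the cross-ratio, so the character value is $\alpha\bigl(w((x_1,x_3),(x_2,x_4))\bigr)$. The right hand side is therefore $\mathcal{B}(\bar u\otimes u,\bar v\otimes v)$, where $\mathcal{B}$ restricts both arguments to $Y$ and pairs them by the matrix
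\[R:=\frac{\epsilon\beta}{(q-1)^2}\sum_{\alpha\ne1}c_\rho(\alpha)C_\alpha.\]
By Lemmas~\ref{eigen} and~\ref{deligne}, $RJ$ acts on each isotypic part of $\CC[Y]$ by a scalar of size $O(q^{-3}q^{5/2})$. Hence $\|R\|\ll q^{-1/2}$.
\end{proof}

\subsection{Principal series and subfields}\label{subfields}

For a nontrivial character $\chi_0$ of $k^\times$ define a unit vector in $\CC[Y]$ by
\begin{equation}\label{xi}
\xi(x_1,x_2):=\frac{\bar\chi_0(x_1-x_2)}{\sqrt{q(q-1)}}\qquad(x_1,x_2\in k),
\end{equation}
and by $\xi:=0$ if a coordinate is $\infty$. It is fixed by $\mathsf{N}$, and $\mathsf{A}$ acts on it by a nontrivial character. So it generates a quotient of the principal series induced from that character. If $\chi_0^2\neq1$, this principal series is irreducible. If $\chi_0$ is quadratic, it is the sum of a twisted Steinberg representation and $\chi_0\circ\det$, and the latter does not occur in $\CC[Y]$. In both cases $\xi\in V_\rho$ for a ramified representation $\rho=\rho(\chi_0)$.

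Lemma~\ref{crossing} implies $\|P_\rho(u\otimes v)\|^2\ll q^{-1/2}$ for all unit vectors $u,v$. The next lemma, which is not needed for the theorems, shows that this order can be attained.

\begin{lemma}\label{sharp}
Suppose that $k$ has a subfield $k_0$ with $q_0=\sqrt q$ elements. Let $\chi_0$ be trivial on $k_0^\times$ with $\chi_0^2\ne1$, and let $u$ be the indicator function of $\PP^1(k_0)$ scaled to have norm $1$. Then
\[\|P_{\rho(\chi_0)}(u\otimes u)\|^2\ge\frac{q_0-1}{(q_0+1)^2}\sim q^{-1/2}.\]
\end{lemma}

\begin{proof}
For $z\in\PP^1(k_0)$ choose $\gamma_z\in\PGL_2(k_0)$ with $\gamma_z\infty=z$. For $z\neq z'$, the torus fixing $z$ and $z'$ acts on $\gamma_z\xi$ and $\gamma_{z'}\xi$ by mutually inverse characters, and these differ because $\chi_0^2\neq1$. So the $q_0+1$ vectors $\gamma_z\xi\in V_\rho$ are orthonormal. Each has inner product $q_0(q_0-1)/((q_0+1)\sqrt{q(q-1)})$ with $u\otimes u$. The claim follows from Bessel's inequality.
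\end{proof}

\subsection{Hecke operators}

For $\mpr\notin S$ let $E_\mpr$ be the average of the right translations by $\KK_\mpr a_\mpr\KK_\mpr$. With $\lambda_i(\mpr)$ the normalized Hecke eigenvalue of $\pi_i$ we have
\[E_\mpr\phi_i=s_i(\mpr)\phi_i,\qquad s_i(\mpr)=\frac{\lambda_i(\mpr)\sqrt p}{p+1}.\]
We extend $s_i$ multiplicatively to squarefree ideals. For $h$ supported outside $S$, the projection of $h\phi_i$ to the vectors that are spherical outside $S$ is $\Omega_i(h)\phi_i$, where $\Omega_i(h):=\langle h\phi_i,\phi_i\rangle$ is the product of the local spherical functions. These satisfy
\begin{equation}\label{spherical}
\Omega_i(a_\mpr)=s_i(\mpr)\ll p^{\theta-1/2},\qquad\Omega_i(a_\mpr^{-1})=\overline{s_i(\mpr)},\qquad\Omega_i(a_\mpr^2)\ll p^{2\theta-1}.
\end{equation}
Consider the space of square-integrable automorphic functions with central character $1$ or $\omega$. On the orthogonal complement of its one-dimensional subrepresentations, the spectral decomposition gives
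\begin{equation}\label{gap}
\|E_\mpr\|\le2p^{\theta-1/2}.
\end{equation}
We shall also use
\begin{equation}\label{pnt}
\sum_{H<p\le H^2}|s_i(\mpr)|^2=\log2+o(1)\qquad(H\to\infty).
\end{equation}
Indeed, $L^S(s,\pi_i\times\tilde\pi_i)$ has a simple pole at $s=1$ and no zeros on $\Re s=1$ by \cite{Sh}, and minus its logarithmic derivative has nonnegative coefficients. Higher prime powers are negligible because $\theta<1/4$. The Wiener--Ikehara theorem gives $\sum_{p\le x}|\lambda_i(\mpr)|^2\log p\sim x$, and \eqref{pnt} follows by partial summation.

\subsection{Vector-valued forms}

The cosets in $\KK_\mq a_\mq\KK_\mq/\KK_\mq$ are indexed by $\PP$. We take the representatives
\[g_x:=\begin{pmatrix}\varpi_\mq&x\\0&1\end{pmatrix}\quad(x\in k,\text{ lifted to }\mo_\mq),\qquad g_\infty:=\begin{pmatrix}1&0\\0&\varpi_\mq\end{pmatrix},\]
so that $\kappa g_x\in g_{\kappa x}\KK_\mq$ for $\kappa\in\KK_\mq$. To a $\KK_\mq$-invariant automorphic form $\phi$ we attach the $\CC[\PP]$-valued function
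\[F_\phi(g)(x):=(q+1)^{-1/2}\phi(gg_x).\]
It satisfies
\begin{equation}\label{gram}
\|F_\phi(g)\|\le\|\phi\|_\infty,\qquad\langle F_\phi(g),F_{\phi'}(g)\rangle=E_\mq(\phi\overline{\phi'})(g).
\end{equation}
We abbreviate $F_i:=F_{\phi_i}$. For $h\in\GL_2(\A)$ supported outside $S\cup\{\mq\}$ we define the main quantity of the paper,
\[M_\rho(h):=\int_X\bigl\|P_\rho\bigl(F_1(g)\otimes F_2(gh)\bigr)\bigr\|^2\,dg.\]
It is nonnegative, and at each prime $\mpr\notin S\cup\{\mq\}$ it is invariant under $Z(K_\mpr)$ and bi-invariant under $\KK_\mpr$.

For a unit vector $\xi\in V_\rho$ put
\[\Theta_\xi(\phi,\phi')(g):=\langle F_\phi(g)\otimes F_{\phi'}(g),\xi\rangle=\frac1{q+1}\sum_{x_1,x_2}\bar\xi(x_1,x_2)\,\phi(gg_{x_1})\phi'(gg_{x_2}).\]
This is bilinear in $(\phi,\phi')$ and commutes with right translation at places other than $\mq$. Under $\KK_\mq$ it transforms according to $\rho$, so it is orthogonal to all one-dimensional automorphic representations. Averaging over $\KK_\mq$ and using Schur orthogonality, we find
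\begin{equation}\label{schur}
\|\Theta_\xi(\phi_1,h\phi_2)\|^2=M_\rho(h)/\dim\rho.
\end{equation}

\subsection{$L$-functions on $\GL_2\times\GL_2$}

\begin{lemma}\label{RS}
Given a compact set of unitary characters of $K_\infty^\times$, one can choose $\phi_1,\phi_2$ with the following property. Let $\chi$ have conductor $\mq$ and archimedean component in that set. Let $\chi_0$ be the character of $k^\times$ defined by $\chi_\mq$, and put $\rho:=\rho(\chi_0)$. Then
\[|L(1/2,\pi_1\times\pi_2\otimes\chi)|^2\ll(\log q)^8\bigl(1+q^2M_\rho(1)\bigr).\]
\end{lemma}

\begin{proof}
Let $\psi$ be the standard character of $K\backslash\A$. Let $W_1$ and $W_2$ be the Whittaker functions of $\phi_1$ and $\phi_2$ with respect to $\psi$ and $\bar\psi$, factorized so that $W_{i,v}(1)=1$ for $v\notin S$. Take $\xi$ as in \eqref{xi}, and let $\Theta_N$ be the constant term of $\Theta:=\Theta_\xi(\phi_1,\phi_2)$. For $\kappa\in\KK$ and large $\Re s$ put
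\[I(s,\kappa):=\int_{K^\times\backslash\A^\times}\Theta_N(a(y)\kappa)\,\chi(y)|y|^{s-1}\,d^\times y.\]
Inserting the Whittaker expansions gives $I(s,\kappa)=\prod_vI_v(s,\kappa_v)$, where for $v\neq\mq$
\[I_v(s,\kappa_v)=\int_{K_v^\times}W_{1,v}(a(y)\kappa_v)W_{2,v}(a(y)\kappa_v)\,\chi_v(y)|y|^{s-1}\,d^\times y.\]
The local integrals converge absolutely and locally uniformly for $\Re s>2\theta$. Put $S':=S\cup\{\mq\}$ and $\mathcal{L}(s):=L^{S'}(s,\pi_1\times\pi_2\otimes\chi)$. The factors outside $S'$ multiply to $\mathcal{L}(s)/L^{S'}(2s,\omega\chi^2)$, see \cite{Ja}. This continues $I(s,\kappa)$ to the critical line.

Since $\Theta$ is rapidly decreasing, its inner product with the Eisenstein series of a section $f$ unfolds to a constant multiple of $\int_\KK I(s,\kappa)\bar f(\kappa)\,d\kappa$, and this identity persists under continuation. We sum over an orthonormal basis of sections and apply the Plancherel formula for the continuous spectrum (\cite{GJ}, cf.\ \cite[Section~2.2]{BH}). Together with \eqref{schur} this gives
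\begin{equation}\label{plancherel}
\int_\RR\int_\KK|I(1/2+it,\kappa)|^2\,d\kappa\,dt\ll\|\Theta\|^2\ll q^{-1}M_\rho(1).
\end{equation}

At $\mq$ we have
\[I_\mq(s,1)=\frac1{q+1}\int_{K_\mq^\times}\sum_{x_1,x_2\in k}\bar\xi(x_1,x_2)\psi_\mq(y(x_1-x_2))\,(W_{1,\mq}W_{2,\mq})(a(y\varpi_\mq))\,\chi_\mq(y)|y|^{s-1}\,d^\times y.\]
The Whittaker functions vanish for $|y|>q$, and the sum over $x_1,x_2$ vanishes for $|y|\le1$. For $|y|=q$ that sum is a multiple of a Gauss sum. It equals $\bar\chi_\mq(y)$ times a constant of modulus $q/\sqrt{q-1}$. Hence $|I_\mq(1/2+it,1)|\asymp q^{-1}$. The same holds at every $\kappa_\mq$ that is upper triangular modulo $\mq$, because $\xi$ is an eigenvector of $\mathsf{AN}$. These $\kappa_\mq$ have measure $1/(q+1)$, so
\begin{equation}\label{localq}
\int_{\KK_\mq}|I_\mq(1/2+it,\kappa_\mq)|^2\,d\kappa_\mq\gg q^{-3}.
\end{equation}

At the places in $S$ we choose the vectors through their Kirillov models. At finite $v\in S$ let $W_{i,v}(a(y))$ be a multiple of the indicator function of $\mo_v^\times$. At archimedean $v$ let it be a nonnegative smooth bump sufficiently close to $y=1$. Then $I_v(1/2+it,1)\neq0$ for $v\in S$, $|t|\le1/2$ and all $\chi_v$ under consideration. These parameters range over a compact set, so by continuity $\int_{\KK_v}|I_v(1/2+it,\kappa_v)|^2\,d\kappa_v\gg1$.

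For $|t|\le1/2$ we have the standard bound $L^{S'}(1+2it,\omega\chi^2)\ll(\log q)/\delta(t)$. Here $\delta(t):=\min(1,|t-t_0|)$ if this function has a pole at a real point $t_0$, and $\delta(t):=1$ otherwise. From \eqref{plancherel} and \eqref{localq} we obtain
\begin{equation}\label{meanvalue}
\int_{-1/2}^{1/2}|\mathcal{L}(1/2+it)|^2\,\delta(t)^2\,dt\ll q^2(\log q)^2M_\rho(1).
\end{equation}

It remains to pass to $t=0$. The function $\mathcal{L}$ is entire, because $\pi_2\otimes\chi$ ramifies at $\mq$ while $\pi_1$ does not. By the convexity bound it is $q^{O(1)}$ on the disc $|s-1/2|\le1$. So $\mathcal{L}(1/2+it)$ differs by at most $1$ on $[-1/2,1/2]$ from its Taylor polynomial $G(t)$ of some degree $n\asymp\log q$. Let $G_0$ be the maximum of $|G|$ on this interval. Markov's inequality gives $|G'|\le2n^2G_0$ there, so $|G|\ge G_0/2$ on a subinterval of length $1/(4n^2)$. The integral of $\delta^2$ over that subinterval is $\gg n^{-6}$. Now \eqref{meanvalue} yields $G_0^2\ll(\log q)^8(1+q^2M_\rho(1))$. The lemma follows, since the omitted Euler factors are $O(1)$ at $s=1/2$.
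\end{proof}

\subsection{Triple product $L$-functions}

\begin{lemma}\label{triple}
In the situation of Theorem~\ref{thm2}, let $\phi_1,\phi_2$ be spherical at all places. Then
\[\sum_{\pi\in\mathcal{F}(\rho,T)}\frac{L(1/2,\pi_1\times\pi_2\times\pi)}{L(1,\pi,\Ad)}\ll_Tq^2M_\rho(1).\]
\end{lemma}

\begin{proof}
For $x\ne x'$ we have $\langle g_x\phi_i,g_{x'}\phi_i\rangle=\Omega_i(a_\mq^2)=o(1)$. So on functions $u\in\CC[\PP]$ with sum zero, the $\KK_\mq$-map $u\mapsto\sum_xu(x)g_x\phi_i$ is $1+o(1)$ times an isometry. The space $V_\rho$ lies in the tensor square of this subspace. Hence for an orthonormal basis $(\xi_j)$ of $V_\rho$, the vectors
\[\Xi_j:=\frac1{q+1}\sum_{x_1,x_2}\bar\xi_j(x_1,x_2)\,g_{x_1}\phi_1\otimes g_{x_2}\phi_2\in\pi_1\otimes\pi_2\]
are orthogonal, have a common norm $\asymp q^{-1}$, and span a copy of $\rho$.

For $\pi\in\mathcal{F}(\rho,T)$ choose orthonormal vectors $\varphi_j\in\pi$ that are spherical away from $\mq$ and span a copy of $\rho$, such that $\varphi:=\sum_j\Xi_j\otimes\varphi_j$ is $\KK_\mq$-invariant. Then $\|\varphi\|^2\asymp q^{-1}$. Ichino's formula \cite{Ic} gives
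\begin{equation}\label{ichino}
\Bigl|\sum_j\int_X\Theta_{\xi_j}(\phi_1,\phi_2)\,\varphi_j\Bigr|^2\asymp_T\frac{L(1/2,\pi_1\times\pi_2\times\pi)}{L(1,\pi,\Ad)}\int_{\PGL_2(K_\mq)}\langle g\varphi,\varphi\rangle\,dg,
\end{equation}
where the image of $\KK_\mq$ has measure $1$. The local integrals converge because $3\theta<1/2$. At the real places they are quotients of gamma factors \cite{Wa}, which are $\asymp_T1$.

We claim that $\langle a_\mq^n\varphi,\varphi\rangle=0$ for $n\ge1$. Conjugation by $a_\mq^n$ carries the upper unipotent subgroup of $\KK_\mq$ into the principal congruence subgroup of level $\mq$. The latter fixes $\varphi$ when it acts on any one of the three tensor factors. So in the first argument we may project each factor of $\varphi$ to its $\mathsf{N}$-invariants. The projected vector is fixed by $\mathsf{A}$. Since $\mathsf{A}$ acts trivially on $\CC[\PP]^{\mathsf{N}}$, it vanishes by \eqref{jacquet}. This proves the claim.

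By the Cartan decomposition, the integral on the right of \eqref{ichino} is therefore $\|\varphi\|^2\asymp q^{-1}$. By Cauchy--Schwarz in $j$ and Bessel's inequality in $\pi$, the left hand side summed over $\pi$ is at most
\[\dim\rho\sum_j\|\Theta_{\xi_j}(\phi_1,\phi_2)\|^2=(\dim\rho)\,M_\rho(1).\qedhere\]
\end{proof}

\section{Part II: Subconvexity and resonance}\label{partII}

\subsection{Heuristic explanation of the saving}

This subsection is not used in the proofs. Take $K=\mathbb{Q}$ and $\pi_1=\pi_2$, with real Hecke eigenvalues $\lambda(p)$. After a spectral expansion, Lemma~\ref{crossing} says roughly that for squarefree $r$
\[M_\rho(a_r)=O(q^{-1})+q^{-1/2}\,\mathbf{E}_\varpi\Bigl[\eps_\varpi\frac{\lambda_\varpi(r)}{\sqrt r}\Bigr].\]
Here $\mathbf{E}_\varpi$ is a weighted average over a dual family of about $q^2$ automorphic representations, and the factors $\eps_\varpi$ are bounded. Estimating them trivially gives $M_\rho(1)\ll q^{-1/2}$, which is the Burgess threshold.

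In the dual family, $\lambda_\varpi(p)$ has mean about $\lambda(p)^2/\sqrt p$. If the $\eps_\varpi$ did not cancel at all, we would therefore expect $M_\rho(a_p)\approx\lambda(p)^2M_\rho(1)/p$. However, each representation counted by $M_\rho(1)$ has two nearly orthogonal oldforms at level $p$, and each of them already contributes this much to $M_\rho(a_p)$. So once the factors $\eps_\varpi$ are inserted, $\lambda_\varpi(p)$ must have mean at least about $2\lambda(p)^2/\sqrt p$.

For one prime there is no contradiction. For many primes together, two distributions with these different means have an unbounded density ratio, and the ratio must be supplied by $\eps_\varpi/(\sqrt q\,M_\rho(1))$. A resonator of length $q^{1/5}$ detects a ratio as large as a power of $\EE(q)$. The term $O(q^{-1})$ limits the length to a power of $q$, which is why the method gives no power saving.

\subsection{Products of cusp forms at auxiliary levels}\label{products}

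The following bound is the core of the paper.

\begin{theorem}\label{thm3}
Uniformly in ramified $\rho$ we have
\[M_\rho(1)\ll_{K,\phi_1,\phi_2}q^{-1/2}\,\EE(q)^{-0.55}.\]
\end{theorem}

We fix $\rho$ and write $M:=M_\rho$. The proof compares a lower and an upper bound for averages of $M(h)$. For $\mpr\notin S\cup\{\mq\}$ put
\[m(\mpr):=\frac{|s_1(\mpr)|^2+|s_2(\mpr)|^2}{1+2p^{\theta-1/2}}.\]

\begin{lemma}\label{lower}
If $\mr$ is squarefree with no prime factor in $S\cup\{\mq\}$, then
\[M(a_\mr)\ge M(1)\prod_{\mpr\mid\mr}m(\mpr).\]
\end{lemma}

\begin{proof}
Fix a unit vector $\xi\in V_\rho$, and put $u:=\Theta_\xi(\phi_1,\phi_2)$ and $u':=\Theta_\xi(\phi_1,a_\mr\phi_2)$. For each factorization $\mr=\ma\mb$ we have
\[\langle u',a_\ma u\rangle=\langle\Theta_\xi(a_\ma^{-1}\phi_1,a_\mb\phi_2),u\rangle.\]
Since $u$ is invariant under $\prod_{\mpr\mid\mr}\KK_\mpr$, we may average the first argument over this group. The factors with $\mpr\mid\ma$ move only $a_\ma^{-1}\phi_1$, and those with $\mpr\mid\mb$ move only $a_\mb\phi_2$. By \eqref{spherical},
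\[\langle u',a_\ma u\rangle=\overline{s_1(\ma)}\,s_2(\mb)\,\|u\|^2.\]
Now put
\[u'':=\prod_{\mpr\mid\mr}\bigl(s_2(\mpr)+\overline{s_1(\mpr)}\,a_\mpr\bigr)u,\qquad\Pi:=\prod_{\mpr\mid\mr}\bigl(|s_1(\mpr)|^2+|s_2(\mpr)|^2\bigr).\]
Expanding the product, we get $\langle u',u''\rangle=\Pi\|u\|^2$.

Suppose that $v$ is $\KK_\mpr$-invariant and orthogonal to the one-dimensional representations. Then $\langle a_\mpr v,v\rangle=\langle E_\mpr v,v\rangle$, so \eqref{gap} gives
\[\|(b+b'a_\mpr)v\|^2\le(|b|^2+|b'|^2)(1+2p^{\theta-1/2})\|v\|^2\qquad(b,b'\in\CC).\]
Applying this to one prime at a time, we obtain $\|u''\|^2\le\Pi\|u\|^2\prod_{\mpr\mid\mr}(1+2p^{\theta-1/2})$. By Cauchy--Schwarz, $\|u'\|^2\ge\|u\|^2\prod_{\mpr\mid\mr}m(\mpr)$, and \eqref{schur} finishes the proof.
\end{proof}

Let $\mathcal{P}$ be a finite set of primes outside $S\cup\{\mq\}$, and let $\mu$ be a compactly supported positive measure on $\prod_{\mpr\in\mathcal{P}}\GL_2(K_\mpr)$, of total mass $|\mu|$. For a function $f$ on this group we write
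\[\mu[f]:=\iint f(h^{-1}h')\,d\mu(h)\,d\mu(h').\]

\begin{lemma}\label{upper}
Uniformly in $\mathcal{P}$ and $\mu$ we have
\[\mu[M]\ll q^{-1}|\mu|^2+q^{-1/2}\prod_{i=1}^2\Bigl(\mu\bigl[|\Omega_i|^2\bigr]+q^{2\theta-1}|\mu|^2\Bigr)^{1/2}.\]
\end{lemma}

\begin{proof}
Define functions on $X$ with values in $\CC[\PP\times\PP]$ by
\[\Phi_i(g):=\int\overline{F_i(gh)}\otimes F_i(gh)\,d\mu(h).\]
A change of variable shows that $M(h^{-1}h')=\int_X\|P_\rho(F_1(gh)\otimes F_2(gh'))\|^2\,dg$. By Lemma~\ref{crossing}, \eqref{gram} and Cauchy--Schwarz,
\[\mu[M]=\int_X\mathcal{B}(\Phi_1(g),\Phi_2(g))\,dg+O(q^{-1}|\mu|^2)\ll q^{-1/2}\|\Phi_1\|\|\Phi_2\|+q^{-1}|\mu|^2.\]
Using \eqref{gram} again, we find
\[\|\Phi_i\|^2=\iint\bigl\|E_\mq\bigl(h\phi_i\cdot\overline{h'\phi_i}\bigr)\bigr\|^2\,d\mu(h)\,d\mu(h').\]
The function $h\phi_i\cdot\overline{h'\phi_i}$ on $X$ is bounded independently of $h$ and $h'$. By \eqref{gap}, its component orthogonal to the one-dimensional representations contributes $O(q^{2\theta-1})$ to the integrand.

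The remaining component contributes at most $\sum_{\eta^2=1}|\langle h\phi_i,h'\phi_i^\eta\rangle|^2$, where $\eta$ runs over Hecke characters and $\phi_i^\eta:=(\eta\circ\det)\phi_i$. A term vanishes unless $\pi_i\otimes\eta\cong\pi_i$. This forces $\eta$ to be unramified outside $S$, which leaves $O(1)$ characters. For each of them $\phi_i^\eta$ is a unit vector that is spherical outside $S$, so
\[|\langle h\phi_i,h'\phi_i^\eta\rangle|=|\Omega_i(h'^{-1}h)|\,|\langle\phi_i,\phi_i^\eta\rangle|\le|\Omega_i(h^{-1}h')|.\]
Hence $\|\Phi_i\|^2\ll\mu[|\Omega_i|^2]+q^{2\theta-1}|\mu|^2$, as required.
\end{proof}

\subsection{The resonator}

We now prove Theorem~\ref{thm3}. Put
\[H:=\log q,\qquad\Lambda:=\frac25\sqrt{\frac H{\log H}}=\frac25\log\EE(q),\qquad\mathcal{P}:=\{\mpr\mid H<p\le H^2\}.\]
For large $q$ the set $\mathcal{P}$ avoids $S\cup\{\mq\}$. All ideals below are squarefree products of primes in $\mathcal{P}$, and $j(\mr)$ denotes the number of prime factors of $\mr$. Let $\mu_\mr$ be the bi-invariant probability measure on the double coset of $a_\mr$ under $\prod_{\mpr\in\mathcal{P}}\KK_\mpr$. We take
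\[\mu:=\sum_{\N\mr\le q^{1/5}}\Lambda^{j(\mr)}\mu_\mr,\qquad Q:=\prod_{\mpr\in\mathcal{P}}\Bigl(1+\frac{\Lambda^2}{p+1}\Bigr).\]

The local computations rest on two facts. First, $a_\mpr^{-1}\in Z(K_\mpr)\KK_\mpr a_\mpr\KK_\mpr$. Second, if $h,h'$ are independent and uniformly distributed in $\KK_\mpr a_\mpr\KK_\mpr$, then $h^{-1}h'$ lies in $\KK_\mpr$ with probability $1/(p+1)$, and otherwise it lies in $Z(K_\mpr)\KK_\mpr a_\mpr^2\KK_\mpr$.

We begin with the total mass. Since $\prod_{\mpr\in\mathcal{P}}(1+1/p)\ll1$, Cauchy--Schwarz gives
\begin{equation}\label{mass}
|\mu|^2\le Q\sum_{\N\mr\le q^{1/5}}\prod_{\mpr\mid\mr}(p+1)\ll Qq^{2/5}.
\end{equation}
In $\mu[|\Omega_i|^2]$ we may drop the condition $\N\mr\le q^{1/5}$ by positivity. By \eqref{spherical},
\[\mu\bigl[|\Omega_i|^2\bigr]\le\prod_{\mpr\in\mathcal{P}}\Bigl(1+\frac{\Lambda^2}{p+1}+2\Lambda|s_i(\mpr)|^2+O(\Lambda^2p^{4\theta-2})\Bigr).\]
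The error terms sum to $O(H^{4\theta})$, which is $o(\Lambda)$ because $4\theta<1/2$. By \eqref{pnt} the product is at most $Q\exp((2\log2+o(1))\Lambda)$. Lemma~\ref{upper} and \eqref{mass} now give
\begin{equation}\label{upperfinal}
\mu[M]\ll q^{-1/2}\,Q\exp\bigl((2\log2+o(1))\Lambda\bigr).
\end{equation}

For the lower bound we expand $\mu[M]$ as a sum over pairs $(\mr,\mr')$. We write $\mr=\ma\mb$ and $\mr'=\ma\mb'$ with $\ma,\mb,\mb'$ pairwise coprime. As $M\ge0$, we may keep only the triples with $\N(\ma\mb\mb')\le q^{1/5}$, and only the event that $h^{-1}h'$ has component in $\KK_\mpr$ at every $\mpr\mid\ma$. On this event $M(h^{-1}h')=M(a_{\mb\mb'})$. By Lemma~\ref{lower},
\begin{equation}\label{truncated}
\mu[M]\ge M(1)\sum_{\N(\ma\mb\mb')\le q^{1/5}}\ \prod_{\mpr\mid\ma}\frac{\Lambda^2}{p+1}\prod_{\mpr\mid\mb\mb'}\Lambda m(\mpr).
\end{equation}
Without the size condition the sum equals
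\[Q':=\prod_{\mpr\in\mathcal{P}}\Bigl(1+\frac{\Lambda^2}{p+1}+2\Lambda m(\mpr)\Bigr).\]
Both $\Lambda^2/p$ and $\Lambda m(\mpr)$ tend to zero uniformly on $\mathcal{P}$, and $\sum_{\mpr\in\mathcal{P}}m(\mpr)=2\log2+o(1)$ by \eqref{pnt}. Therefore
\[Q'=Q\exp\bigl((4\log2+o(1))\Lambda\bigr).\]

To restore the size condition, we regard the summands divided by $Q'$ as a probability distribution on the triples $(\ma,\mb,\mb')$. By Mertens' theorem for $K$, the expectation of $\log\N(\ma\mb\mb')$ is at most
\[\sum_{\mpr\in\mathcal{P}}\Bigl(\frac{\Lambda^2}{p+1}+2\Lambda m(\mpr)\Bigr)\log p=(1+o(1))\Lambda^2\log H=\Bigl(\frac4{25}+o(1)\Bigr)\log q.\]
So the event $\N(\ma\mb\mb')>q^{1/5}$ has probability at most $4/5+o(1)$, and \eqref{truncated} gives
\begin{equation}\label{lowerfinal}
\mu[M]\gg M(1)\,Q\exp\bigl((4\log2+o(1))\Lambda\bigr).
\end{equation}

Comparing \eqref{upperfinal} with \eqref{lowerfinal}, we arrive at
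\[M(1)\ll q^{-1/2}\exp\bigl(-(2\log2+o(1))\Lambda\bigr)=q^{-1/2}\,\EE(q)^{-\frac45\log2+o(1)}.\]
Since $\frac45\log2>0.55$, Theorem~\ref{thm3} follows.\qed

\subsection{Bounds below the Burgess threshold}

Choose $\phi_1,\phi_2$ as in Lemma~\ref{RS}. That lemma and Theorem~\ref{thm3} give
\[|L(1/2,\pi_1\times\pi_2\otimes\chi)|^2\ll q^{3/2}(\log q)^8\,\EE(q)^{-0.55}\ll q^{3/2}\,\EE(q)^{-1/2},\]
which is Theorem~\ref{thm1}. With spherical $\phi_1,\phi_2$, Lemma~\ref{triple} and Theorem~\ref{thm3} give Theorem~\ref{thm2}.\qed

\end{document}
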